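# Restricted isometries from k log N (log log N)⁴ random Fourier measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(k\log N(\log\log N)^4)$ random rows of the $N\times N$ discrete Fourier matrix form a restricted isometry of order $k$, for all $N$ and $k$. Up to the iterated logarithm, this is the conjectured number of Fourier measurements for uniform sparse recovery. The best previous bound was $O(k\log k\log(N/k))$. That bound is sharp for Walsh matrices, so an improvement must use the arithmetic of the cyclic group. Our main tool is a container theorem for near-extremizers of the uncertainty principle.

## 1. Introduction

Let $G=\mathbb Z/N\mathbb Z$, let $P$ be the uniform probability measure on $G$, and put $\chi_\xi(x)=e^{2\pi i x\xi/N}$. Write $f=\sum_\xi\hat f(\xi)\chi_\xi$. The *spectrum* of $f$ is the support of $\hat f$, and $f$ is *$k$-sparse* if its spectrum has at most $k$ elements. We write $\|f\|_q$ for the $L^q(P)$ norm, and $\|f\|_\pi$ for the $L^2(\pi)$ norm when $\pi$ is another probability measure.

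Let $\nu$ be the empirical measure of $m$ independent uniform points of $G$. The corresponding normalized rows of the Fourier matrix have the *restricted isometry property* (RIP) of order $k$ with constant $\delta$ if
$$\big|\|f\|_\nu^2-\|f\|_2^2\big|\le\delta\|f\|_2^2\qquad\text{for all $k$-sparse }f.$$
How large $m$ must be is a basic question of compressed sensing [Ban, Open Problem 6.1]. The conjectured number of Fourier measurements for uniform sparse recovery is $O(k\log N)$ [RV]. For fixed $\delta$ and $2\le k\le N/2$, the sufficient sample sizes are as follows.

| Source | Order of $m$ |
|---|---|
| Candès–Tao [CT] | $k\log^6N$ |
| Rudelson–Vershynin [RV] | $k\log^2k\,\log(k\log N)\log N$ |
| Cheraghchi–Guruswami–Velingker [CGV] | $k\log^3k\log N$ |
| Bourgain [Bou] | $k\log k\log^2N$ |
| Haviv–Regev [HR] | $k\log^2k\log N$ |
| Burstein–Iosevich–Krause [BIK] | $k\log k\log(N/k)$ |
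| **This paper** | $k\log N(\log\log N)^4$ |

All the earlier bounds hold for every unitary matrix with entries of equal modulus. In that generality [BIK] is optimal: Błasiok, Lopatto, Luh, Marcinek and Rao [BLLMR] proved a matching lower bound for Walsh matrices.

Rudelson and Zhou [RZ] treated anisotropic designs with bounded entries, motivated by Fourier sampling in which some coefficients cannot be measured. They proved the restricted eigenvalue condition with $O(k\log N\log^3(k\log N))$ samples. Our theorem also covers such nonuniform Fourier sampling.

**Theorem 1.** *Let $N\ge16$, $1\le k\le N$ and $\delta,\eta\in(0,1/2]$. Let $Q$ be a probability measure on $G$ with $Q\le MP$, and let $\nu$ be the empirical measure of $m$ independent samples from $Q$. There is an absolute constant $C$ such that, if*
$$m\ge C\,\delta^{-2}\log^5(2M/\delta)\cdot k\log(N/\eta)\,(\log\log N)^4,$$
*then with probability at least $1-\eta$ every $k$-sparse $f$ satisfies*
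$$\big|\|f\|_\nu^2-\|f\|_Q^2\big|\le\tfrac\delta2\big(\|f\|_Q^2+\|f\|_2^2\big).$$
*For $Q=P$, this is the RIP of order $k$ with constant $\delta$.*

Every RIP matrix needs $\Omega(k\log(N/k))$ rows [FR, Ch. 10]. Thus, for $k\le N^{1-c}$, random Fourier rows are optimal among all matrices up to the factor $(\log\log N)^4$. We do not remove that factor. The theorem improves on [BIK] once $\min(k,N/k)\ge\exp(C(\log\log N)^4)$. For $k=N^c$ with $0<c<1$, it lowers $k\log^2N$ to $k(\log N)^{1+o(1)}$.

Following [RZ], say that $\pi$ satisfies $\mathrm{RE}(k,k_0)$ with constant $K$ if $\|\hat f1_J\|_{\ell_2}\le K\|f\|_\pi$ whenever $|J|\le k$ and $\|\hat f1_{J^c}\|_{\ell_1}\le k_0\|\hat f1_J\|_{\ell_1}$.

**Corollary 2.** *Each statement below holds with probability at least $1-1/N$.*

1. *If $Q=P$ and $m\ge Ck\log N(\log\log N)^4$, then $\ell_1$ minimization recovers every $k$-sparse function exactly from its samples.*
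2. *If $Q\le MP$ satisfies $\mathrm{RE}(k,k_0)$ with constant $K$ and $m\ge C_{M,K,k_0}\,k\log N(\log\log N)^4$, then $\nu$ satisfies it with constant $2K$.*

*Proof.* Apply Theorem 1 with sparsity $\min(2k,N)$. Part 1 holds because RIP of order $2k$ with $\delta<1/3$ implies exact recovery [FR, Ch. 6].

For part 2, we may take $J$ to index the $k$ largest coefficients. Split $\hat f$ into blocks of size $k$ in order of decreasing modulus. Their $\ell_2$ norms sum to at most $(2+k_0)\|\hat f1_J\|_{\ell_2}$. Applying the theorem to pairs of blocks gives
$$\|f\|_\nu^2\ge\|f\|_Q^2-\delta M(2+k_0)^2\|\hat f1_J\|_{\ell_2}^2.$$
Now take $\delta$ small. ∎

**Outline.** If a sparse function has substantial $L^2$ mass at a large height, its spectrum and its level set nearly saturate the uncertainty principle. Section 3 shows that part of the spectrum then lies in a small set with a short description. When the additive energy is large, this follows from Freiman theory. When it is small, we use a new argument that recovers a level set from a compressed multiplication operator. Section 4 iterates this to decompose any sparse function, and Section 5 applies a union bound over the descriptions.

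The use of level sets follows [Bou, HR]. The idea of charging corrections at all scales to one potential, used in Lemma 5, comes from [BIK].

## 2. Conventions and tools

Write $\|f\|_A=\sum|\hat f(\xi)|$, and let $\Pi_B$ be the Fourier projection onto $B\subset G$. Functions also act on $L^2(P)$ by multiplication, and $\|\cdot\|$ is the operator norm. The additive energy $\mathcal E(S)$ is the number of solutions of $a+b=c+d$ in $S$. *Dyadic* means of the form $2^j$ with $j\in\mathbb Z$. The letters $C,c$ denote positive absolute constants.

In Sections 2–4, fix an integer $\ell\ge C_0\log\log N$ and put
$$\Lambda=e^\ell,\qquad D=D(\ell)=\ell\log^2\ell.$$
We take the absolute constant $C_0$ so large that $C(\log N+\ell)\le\Lambda^{1/100}$ for the constants $C$ arising in those sections.

**Cost.** A *word* is an integer in $[0,N\Lambda]$. We build sets and functions from lists of words, using rules that depend only on $N,k,\ell$. The rules may involve arbitrary fixed choices and need not be efficient. An object has *cost at most $t$* if it is built from at most $t$ words. Lists can be concatenated with separators, so costs add up to a constant factor. The point of the definition is that
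$$\text{at most }(N\Lambda)^{2t}\text{ objects have cost at most }t.\tag{1}$$

Besides the scalar inequalities of Hoeffding, Chernoff and Bernstein, we use the following results.

**(T1) Talagrand's inequality** [Bq]. Let $V=\sup_\varphi\frac1t\sum_{i\le t}(\varphi(x_i)-\mathbb E\varphi)$, where the $x_i$ are i.i.d. and the real functions $\varphi$ satisfy $|\varphi|\le1$ and $\mathbb E\varphi^2\le v$. With probability at least $1-e^{-u}$,
$$V\le\tfrac32\mathbb EV+C\big(\sqrt{vu/t}+u/t\big).$$

**(T2) Matrix Bernstein** [Tro]. Let $Y_1,\dots,Y_t$ be i.i.d. $N\times N$ matrices with $\|Y_1\|\le L$ and $\|\mathbb EY_1^*Y_1\|,\|\mathbb EY_1Y_1^*\|\le v$. With probability at least $0.999$,
$$\Big\|\frac1t\sum Y_i-\mathbb EY_1\Big\|\le C\Big(\sqrt{\frac{v\log N}t}+\frac{L\log N}t\Big).$$

**(T3) Uniform convexity** [BCL]. For complex vectors and $1<p\le2$,
$$\Big\|\frac{a+b}2\Big\|_{\ell_p}^2+(p-1)\Big\|\frac{a-b}2\Big\|_{\ell_p}^2\le\frac{\|a\|_{\ell_p}^2+\|b\|_{\ell_p}^2}2.$$

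**(T4) Balog–Szemerédi–Gowers** [TV, §2.5]. If $\mathcal E(S)\ge|S|^3/K$ with $K\ge2$, there is $S'\subset S$ with $|S'|\ge K^{-C}|S|$ and $|S'+S'|\le K^C|S'|$.

**(T5) Raghavan's Freiman–Ruzsa theorem** [Rag, Theorem 1.4]. Suppose $|S+S|\le K|S|$, and put $d=C\log(3K)\log\log(3K)$. Then $S$ is covered by $e^d$ translates of a set $H+\phi(\Gamma)$ of size at most $e^d|S|$. Here $H$ is a subgroup, $\phi:\mathbb Z^{d'}\to G$ is a homomorphism with $d'\le d$, and $\Gamma$ is the set of lattice points of a symmetric convex body in $\mathbb R^{d'}$.

**(T6)** [TV, Lemma 3.33]. Such a set $\Gamma$ contains a generalized arithmetic progression of rank at most $d'$ and size at least $(Cd)^{-7d/2}|\Gamma|$.

The first lemma is Maurey's empirical method [Pis].

**Lemma 3.** *Let $\|g\|_A\le W$, $y>0$, and $t=\lceil C(W/y)^2\log N\rceil$.*

*(a) There is $h=\frac{2W}t\sum_{j\le t}c_j\chi_{\xi_j}$, with $c_j\in\{\pm1,\pm i\}$, such that $\|g-h\|_\infty\le y/8$.*

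*(b) If $y\le W$, there is a set $B$ of cost $O(t)$ with $\{|g|\ge y\}\subset B\subset\{|g|\ge y/2\}$.*

*Proof.* The function $g/(2W)$ is a convex combination of the functions $\pm\chi_\xi,\pm i\chi_\xi$. Sample $t$ terms and apply Hoeffding's inequality at each point. This gives (a). For (b), choose an integer $j$ with $2Wj/t\in[5y/8,7y/8]$ and take $B=\{|h|/(2W)\ge j/t\}$. ∎

**Lemma 4.** *If $|S|\le n$ and $\mathcal E(S)\ge\Lambda^{-224}n^3$, there is a set $T$ of cost $O(D)$ with $|T|\le e^{CD}n$ and $|S\cap T|\ge e^{-CD}n$.*

*Proof.* Since $\mathcal E(S)\le|S|^3$, we have $|S|\ge\Lambda^{-75}n$. By (T4) and (T5), for some $d=O(\ell\log\ell)$, a translate of $H+\phi(\Gamma)$ has size at most $e^dn$ and contains at least $e^{-Cd}n$ points of $S$. Let $\Gamma_0\subset\Gamma$ be the progression from (T6).

Twice a symmetric convex body is covered by $9^d$ translates of half of it, so $|\Gamma-\Gamma_0|\le9^d|\Gamma|$. Each point of $\Gamma$ lies in $|\Gamma_0|$ of the translates $z+\Gamma_0$ with $z\in\Gamma-\Gamma_0$. By averaging, some translate $T$ of $H+\phi(\Gamma_0)$ contains at least $e^{-Cd\log d}n\ge e^{-CD}n$ points of $S$.

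To specify $T$, give a generator of $H$, a base point, and at most $d$ steps and lengths. The lengths may be taken to be at most $N$. ∎

**Lemma 5.** *Let $\|g\|_A\le W$, let $s_1,\dots,s_J>0$, and let $B_1\subset\dots\subset B_J$ satisfy $|B_J|\max|\hat g|\le e^qW$ for an integer $q\ge2$. There are functions $h_j$ and integers $u_j\ge0$ with*
$$\|\Pi_{B_j}g-h_j\|_\infty\le s_j,\qquad\sum_ju_js_j^2\le CqW^2.$$
*The function $h_j$ is determined by $q$, by $(s_i,B_i)_{i\le j}$, and by $u_i$ records for each $i\le j$. A record consists of a point of $G$ and a Gaussian integer of modulus at most $8W/s_i+1$.*

*Proof.* Put $p=q/(q-1)$. We keep a list of convex constraints, all satisfied by $g$, and let $h$ be the unique minimizer of $\|\hat h\|_{\ell_p}$ subject to them. Initially the list is empty.

In round $j$, while some $x$ has $|\Pi_{B_j}g(x)-h(x)|>s_j$, record $x$ and a Gaussian integer $z$ nearest to $8\Pi_{B_j}g(x)/s_j$. Add the constraint
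$$|\Pi_{B_j}h(x)-zs_j/8|\le s_j/8.$$
During round $j$, the minimizer has spectrum in $B_j$, because $\Pi_{B_j}$ preserves all current constraints. Hence consecutive minimizers $h,h'$ satisfy
$$s_j/2\le|h'(x)-h(x)|\le|B_J|^{1/q}\|\hat h'-\hat h\|_{\ell_p}.$$
Their midpoint satisfies the old constraints, so (T3) gives
$$\|\hat h'\|_{\ell_p}^2-\|\hat h\|_{\ell_p}^2\ge\tfrac{p-1}2\|\hat h'-\hat h\|_{\ell_p}^2.$$
Every minimizer has norm at most
$$\|\hat g\|_{\ell_p}\le W^{1/p}\max|\hat g|^{1/q}\le eW|B_J|^{-1/q}.$$
Summing over the updates gives $\sum u_js_j^2\le CqW^2$, where $u_j$ counts the updates in round $j$. In particular, each round ends. Let $h_j$ be its last minimizer. ∎

## 3. The container theorem

**Proposition 6.** *Let $S\subset G$ have $n\ge1$ elements and let $\tau$ be a positive integer. Put $\beta=\tau^{-1/2}$ and $\alpha=\tau/n$. Let $\mu$ be a probability measure on $G$, let $a_\xi,b_x\in\{\pm1,\pm i\}$, and set*
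$$F(x)=\frac1n\sum_{\xi\in S}a_\xi\chi_\xi(x),\qquad F^*(\xi)=\sum_x\mu(x)b_x\chi_\xi(x).$$
*Suppose that*
$$|F|\ge\beta\text{ on }\operatorname{supp}\mu,\qquad|F^*|\ge\beta\text{ on }S,\qquad\mu\le(\Lambda/\alpha)P.\tag{2}$$
*Then there is a set $B$ of cost $O(D\tau)$ with $P(B)\le e^{CD}\alpha$ and $\mu(B)\ge1/4$.*

Parseval's identity gives $P(|F|\ge\beta)\le\alpha$, and (2) says that this is sharp up to a factor $\Lambda$. Lemma 3 alone would give cost $O(\tau\log N)$. The gain is the replacement of $\log N$ by $D$.

*Proof.* If $\tau\ge n$, take $B=G$. Assume $\tau<n$, and set
$$\theta=\Lambda^{-7},\qquad\zeta=\Lambda^{-32},\qquad\kappa=\zeta^7=\Lambda^{-224}.$$
Apply Lemma 4 repeatedly to remove disjoint pieces $S_\gamma\subset T_\gamma$ from $S$, until the remainder $S_0$ has $\mathcal E(S_0)<\kappa n^3$. Each piece has at least $e^{-CD}n$ elements, so there are at most $e^{CD}$ pieces.

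Put $F_0=\Pi_{S_0}F$ and $F_1=F-F_0$. At least one of the sets $\{|F_0|\ge\beta/2\}$ and $\{|F_1|\ge\beta/2\}$ has $\mu$-measure at least $1/2$.

### Case 1: $\mu(|F_1|\ge\beta/2)\ge1/2$

Consider the random function that equals $|S_\gamma|^{-1}\sum_{\xi\in S_\gamma}a_\xi\chi_\xi$ with probability $|S_\gamma|/n$, and zero with the remaining probability. It is bounded by $1$ and has mean $F_1$. Let $g$ be the average of $32\tau$ independent copies.

At each point, Chebyshev's inequality gives $|g-F_1|\le\beta/4$ with probability at least $1/2$. We can therefore fix an outcome with $\mu(|g|\ge\beta/4)\ge1/4$. It satisfies
$$\|g\|_A\le1,\qquad\max|\hat g|\le e^{CD}/n,\qquad\|g\|_2^2\le e^{CD}/n.$$

The spectrum of $g$ lies in the union of the sampled sets $T_\gamma$. This union has size at most $e^{CD}n$ and cost $O(D\tau)$. Lemma 5, with one round and $q=O(D)$, gives $h$ of cost $O(D\tau)$ with $\|g-h\|_\infty\le\beta/16$.

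Take $B=\{|h|\ge3\beta/16\}$. Then $\mu(B)\ge1/4$ and $P(B)\le P(|g|\ge\beta/8)\le e^{CD}\alpha$.

### Case 2: $\mu(|F_0|\ge\beta/2)\ge1/2$

By (2),
$$(\beta/2)^4\frac{\alpha}{2\Lambda}\le\|F_0\|_4^4\le\frac{\mathcal E(S_0)}{n^4}\le\frac\kappa n.$$
Since $\alpha\beta^2=1/n$, it follows that
$$\beta^2\le32\Lambda\kappa\le\zeta^6.\tag{3}$$

**Step 1: a set that contains most of $S_0$ but little of most of its translates.**

Sample $x_1,\dots,x_t$ independently from $\mu$, where $t=\lceil C\ell\tau\rceil$. Put
$$\tilde F(\xi)=\frac1t\sum_jb_{x_j}\chi_\xi(x_j),\qquad Z=\{|\tilde F-F^*|>\beta/4\}.$$
We claim that some outcome satisfies
$$|Z\cap(h\pm S_0)|\le\zeta n\qquad\text{for all }h\in G\text{ and both signs}.\tag{4}$$

Fix one of these $2N$ sets $Y=h\pm S_0$ and put $r=\lceil\zeta n\rceil$. We may assume $|Y|\ge r$. Let $V$ be the average of the $r$ largest values of $|\tilde F-F^*|$ on $Y$. By the Cauchy–Schwarz and Hoeffding inequalities,
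$$\mathbb EV\le\frac\beta{16}+\frac1r\sum_{\xi\in Y}\mathbb E\Big(|\tilde F(\xi)-F^*(\xi)|-\frac\beta{16}\Big)_+\le\frac\beta{16}+\frac{2\beta}\zeta e^{-ct/\tau}\le\frac\beta8.$$

The variable $V$ has the form in (T1), with the functions
$$\varphi(x)=\operatorname{Re}\frac{b_x}r\sum_{\xi\in Y'}\omega_\xi\chi_\xi(x),\qquad Y'\subset Y,\quad|Y'|=r,\quad|\omega_\xi|=1.$$
By (2) and Parseval's identity, $\int\varphi^2d\mu\le\Lambda/(\alpha r)\le\Lambda\beta^2/\zeta$. Take $u=\log(4N)$. With probability at least $1-1/(4N)$,
$$V\le\frac{3\beta}{16}+C\beta\big(\sqrt{\Lambda\beta^2u/\zeta}+\beta u\big)<\frac\beta4,$$
where the last inequality uses (3). This forces $|Z\cap Y|<r$, and a union bound proves (4).

Fix such an outcome and let $X=\{|\tilde F|\ge3\beta/4\}$. This set has cost $O(\ell\tau)$, and
$$S\setminus Z\subset X\subset S^*\cup Z,\qquad\text{where }S^*=\{|F^*|\ge\beta/2\}.$$
Since $\sum|F^*|^2=N\sum\mu(x)^2\le\Lambda/\alpha$, we have $|S^*|\le4\Lambda n$.

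Let $H$ be the set of $h$ such that $|(h\pm S_0)\cap X|>2\zeta n$ for at least one sign. By (4), such an $h$ has $|(h\pm S_0)\cap S^*|>\zeta n$ for that sign. For either sign, Cauchy–Schwarz on the Fourier side gives
$$\sum_h|(h\pm S_0)\cap S^*|^2\le\sqrt{\mathcal E(S_0)\mathcal E(S^*)}\le8\kappa^{1/2}\Lambda^{3/2}n^3.$$
Thus $|H|\le16\kappa^{1/2}\Lambda^{3/2}\zeta^{-2}n\le\zeta n$. With $X_2=X$, $X_1=H$ and $X_0=\varnothing$, we have shown
$$\frac{|(h\pm S_0)\cap X_i|}n\le2\zeta+1_{X_{i-1}}(h)\qquad(i=1,2;\ h\in G).\tag{5}$$
We will not need a description of $H$.

Put $f=\Pi_XF_0$. By (4), $\|F_0-f\|_2^2\le\zeta/n$. Hence $\mu(|F_0-f|>\beta/4)\le16\Lambda\zeta\le1/8$, and
$$\mu(|f|\ge\beta/4)\ge3/8,\qquad\|f\|_2^2\le1/n,\qquad\|f\|_A\le1.\tag{6}$$

**Step 2: removing an exceptional set.**

Put $\lambda=\Lambda\beta$. We construct a set $B_0$ of cost $O(\tau)$, with $P(B_0)\le\Lambda^{30}\alpha$, such that $w=1_{G\setminus B_0}$ satisfies
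$$\|wf\|_\infty\le\lambda,\qquad\big\|\,w|f|\,\Pi_H\big\|\le2\theta\lambda.\tag{7}$$

Start with the set $B_0\supset\{|f|\ge\lambda\}$ given by Lemma 3(b). It has cost $O(\tau)$ and measure at most $\alpha$. Let $A=\{|f|>\theta\beta\}$, so that $P(A)\le\theta^{-2}\alpha$.

Suppose some $g$ with spectrum in $H$ has $\|g\|_2=1$ and $\|g1_{A\setminus B_0}\|_2>\theta$. We have $\|g\|_\infty\le\|g\|_A\le\sqrt{|H|}$. Dyadic pigeonholing gives $y\in[\theta/2,\sqrt{|H|}]$ with
$$y^2P\big(\{|g|\ge y\}\cap(A\setminus B_0)\big)\ge\theta^2/\Lambda.$$
Add to $B_0$ the set given by Lemma 3(b) for $g$ and $y$. That set has measure at most $4/y^2$ and cost $O(|H|y^{-2}\log N)$. Repeat while such a $g$ exists.

Each step covers a new part of $A$, so the process ends. The chosen values of $y$ satisfy
$$\sum y^{-2}\le\Lambda\theta^{-2}P(A)\le\Lambda^{29}\alpha.$$
The total added measure is at most $4\Lambda^{29}\alpha$. The total added cost is $O(\zeta n\Lambda^{29}\alpha\log N)=O(\tau)$. At the end $\|1_{A\setminus B_0}\Pi_H\|\le\theta$. Since $w|f|\le\lambda1_{A\setminus B_0}+\theta\beta$, we obtain (7).

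**Step 3: approximating a compressed multiplication operator.**

Let $f_1,\dots,f_4$ be independent copies of
$$\frac1\tau\sum_{j\le\tau}1_{S_0\cap X}(\xi_j)\,a_{\xi_j}\chi_{\xi_j},$$
where the $\xi_j$ are independent and uniform in $S$. Each copy has mean $f$ and cost $O(\tau)$. Put $\Psi=f_1\bar f_2f_3\bar f_4$. We claim that some outcome satisfies
$$\big\|\Pi_X\,w(\Psi-|f|^4)\,\Pi_X\big\|\le\Lambda^{-2}\beta^4.\tag{8}$$

Write $\Pi_i=\Pi_{X_i}$. Let $e$ be one of the four errors $f_l-f$, or its conjugate. By Hoeffding's inequality, $\|e\|_\infty\le\lambda$ with probability at least $0.999$. We next show that, for a fixed function $\phi$ and $i,j\in\{1,2\}$, with probability at least $0.999$,
$$\|\Pi_i\,e\phi\,\Pi_j\|\le\lambda\Big(\sqrt\zeta\,\|\phi\|_\infty+\|\Pi_{i-1}\phi\Pi_j\|+\|\Pi_i\phi\Pi_{j-1}\|\Big).\tag{9}$$

Apply (T2) to $Y=1_{S_0\cap X}(\xi)a_\xi\Pi_i\chi_\xi\phi\Pi_j$. The operator $\bar\chi_\xi\Pi_i\chi_\xi$ is the Fourier multiplier with symbol $h\mapsto1_{X_i}(h+\xi)$. Multiplication operators commute, so the two signs in (5) give
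$$\mathbb EY^*Y\preceq\Pi_j\bar\phi\,(2\zeta+\Pi_{i-1})\,\phi\Pi_j,\qquad\mathbb EYY^*\preceq\Pi_i\phi\,(2\zeta+\Pi_{j-1})\,\bar\phi\Pi_i.$$
Also $\|Y\|\le\|\phi\|_\infty$, and $1/\tau\le\beta\sqrt\zeta$ by (3). Since $C\log N\le\Lambda$, this proves (9). The conjugate case is identical.

Now expand $w(\Psi-|f|^4)$ into 15 terms. Each has the form $\phi_0e_1\cdots e_q$ with $1\le q\le4$. Here the $e_r$ are independent errors, and $\phi_0$ is $w$ times $4-q$ factors equal to $f$ or $\bar f$. Put $\phi_r=\phi_0e_1\cdots e_r$.

Apply (9) to $e_r$ and $\phi_{r-1}$, conditionally on the latter, for every term and all $r,i,j$. There are at most 240 applications. With positive probability they all hold and all four errors are bounded by $\lambda$. Fix such an outcome.

Then $\|\phi_r\|_\infty\le\lambda^{4-q+r}$. The numbers $u_r(i,j)=\lambda^{-(4-q+r)}\|\Pi_i\phi_r\Pi_j\|$ vanish if $i=0$ or $j=0$, and otherwise satisfy
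$$u_r(i,j)\le\sqrt\zeta+u_{r-1}(i-1,j)+u_{r-1}(i,j-1).$$
Iterating, $u_q(2,2)$ is at most $15\sqrt\zeta$ plus at most 16 terms $u_0(i,j)$ with $i,j\ge1$ and $i+j=4-q$.

If $q\ge3$, there are no such terms. If $q\le2$, then $\min(i,j)=1$ and $|\phi_0|\le\lambda^{3-q}w|f|$, so (7) gives $u_0(i,j)\le2\theta$. The left side of (8) is therefore at most $C\theta\lambda^4\le\Lambda^{-2}\beta^4$, as claimed.

**Step 4: recovering the level set.**

The data $n,\tau,X,B_0,\Psi$ have total cost $O(\ell\tau)$. From these data alone, choose by a fixed rule a function $g$ with spectrum in $X$ such that
$$\|g\|_2^2\le1/n,\qquad\big\|\Pi_X\,w(\Psi-|g|^4)\,\Pi_X\big\|\le\Lambda^{-2}\beta^4.$$
Such a function exists, because $f$ is one.

The operator $\Pi_Xw(|f|^4-|g|^4)\Pi_X$ has norm at most $2\Lambda^{-2}\beta^4$. Evaluate its quadratic form at $f$ and at $g$, and subtract:
$$\int w\,(|f|^4-|g|^4)(|f|^2-|g|^2)\,dP\le4\Lambda^{-2}\beta^4/n=4\Lambda^{-2}\beta^6\alpha.$$
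The integrand is nonnegative. It is at least $c\beta^6$ on
$$T=\{w=1,\ |f|\ge\beta/4,\ |g|\le\beta/8\}.$$
Hence $P(T)\le C\Lambda^{-2}\alpha$, and (2) gives $\mu(T)\le C/\Lambda\le1/8$.

Take $B=B_0\cup\{|g|>\beta/8\}$. By (6), $\mu(B)\ge1/4$. Also $P(B)\le(\Lambda^{30}+64)\alpha$, and $B$ has cost $O(\ell\tau)$. ∎

## 4. Decomposing a sparse function

Let $\mathcal S$ be the set of $k$-sparse functions with $\|g\|_2\le1$. In this section $W$ is dyadic with $\sqrt k/\Lambda\le W\le2\sqrt k$, and $\Sigma$ is the set of dyadic numbers in $[1/\Lambda,W]$. Note that $|\Sigma|\le\Lambda^{1/100}$.

**Lemma 7.** *Let $s\in\Sigma$, and suppose that*
$$\|r\|_A\le W,\qquad\max|\hat r|\le\Lambda^2/\sqrt k,\qquad\|(|r|-s)_+\|_2>1/(2\Lambda).$$
*Then there is a set $B$ with $\omega:=\|\Pi_Br\|_A>0$, of size at most $e^{CD}W\omega$ and cost $O(DW\omega/s^2)$.*

*Proof.* By dyadic pigeonholing, there is $y\ge s$ such that $A=\{|r|\ge y\}$ satisfies $y^2P(A)\ge\Lambda^{-3}$.

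Consider nonempty sets $A_1\subset A$ and $S_1\subset\operatorname{supp}\hat r$, and coefficients $a_x,b_\xi\in\{\pm1,\pm i\}$. Put
$$W_1=\sum_{\xi\in S_1}|\hat r(\xi)|,\qquad I=\operatorname{Re}\sum_{x\in A_1}\sum_{\xi\in S_1}|\hat r(\xi)|\,a_xb_\xi\chi_\xi(x).$$
Make the choice that maximizes $I/\sqrt{|A_1|W_1}$.

With the full sets and arbitrary unimodular coefficients, one can achieve $I\ge y|A|$. A unimodular number divided by $\sqrt2$ lies in the convex hull of $\{\pm1,\pm i\}$, so the allowed coefficients achieve $I\ge y|A|/2$. Thus, at the maximizer, $\gamma=I/(|A_1|W_1)\in(0,1]$ satisfies
$$\gamma^2|A_1|W_1\ge\frac{y^2|A|}{4W}.\tag{10}$$

Deleting one element cannot increase the maximized ratio. Since $\sqrt{1-z}\le1-z/2$, each $x\in A_1$ contributes at least $I/(2|A_1|)$ to $I$. Likewise each $\xi\in S_1$ contributes at least $I|\hat r(\xi)|/(2W_1)$. With $\mu=|\hat r|1_{S_1}/W_1$, this gives
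$$\Big|\frac1{|A_1|}\sum_{x\in A_1}a_x\chi_\xi(x)\Big|\ge\frac\gamma2\quad(\xi\in S_1),\qquad\Big|\sum_\xi\mu(\xi)b_\xi\chi_\xi(x)\Big|\ge\frac\gamma2\quad(x\in A_1).$$

Put $\tau=\lceil4/\gamma^2\rceil\le5/\gamma^2$ and $\alpha=\tau/|A_1|$. By (10),
$$\tau\le20WW_1/s^2,\qquad N\alpha\le20\Lambda^3WW_1,\qquad N\alpha\max\mu\le40\Lambda^5\le\Lambda^6.$$
Because $\chi_\xi(x)=\chi_x(\xi)$, we may exchange points and frequencies. Apply Proposition 6 with $S=A_1$ and with $6\ell$ in place of $\ell$. It gives a set $B$ of cost $O(D\tau)$ with $|B|\le e^{CD}N\alpha$ and $\omega\ge W_1/4$. ∎

**Proposition 8.** *Let $g\in\mathcal S$ with $\|g\|_A\le W$. For $s\in\Sigma$ there are functions $h_s$ of cost at most $t_s$, where $t_s\ge1$, and Fourier projections $g_s$ of $g$ with disjoint spectra, such that*
$$\Big\|g-h_s-\sum_{s'\le s}g_{s'}\Big\|_\infty\le2s,\qquad\|(|g_s|-2s)_+\|_2\le e^{-\ell},\qquad\sum_{s\in\Sigma}s^2t_s\le CDW^2.$$

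*Proof.* Write $g=g'+g''$, where $g''$ carries the coefficients of modulus greater than $\Lambda^2/\sqrt k$. Then $\|g''\|_A\le\sqrt k/\Lambda^2\le W/\Lambda$. Lemma 3(a) approximates $g''$ uniformly within $s$ at cost $O(1+W^2\Lambda^{-2}s^{-2}\log N)$. These costs, weighted by $s^2$, sum to $O(W^2)$.

Start with $r=g'$ and go through $s\in\Sigma$ in decreasing order. In round $s$, while $\|(|r|-s)_+\|_2>1/(2\Lambda)$, take the set $B$ from Lemma 7 and replace $r$ by $r-\Pi_Br$. Each step removes a frequency, so the round ends. Let $B_s$ be the union of all sets chosen so far, and let $r_s=g'-\Pi_{B_s}g'$.

The removed masses $\omega$ sum to at most $W$. Therefore $|B_s|\le e^{CD}W^2$, and so $|B_s|\max|\hat g'|\le e^{CD}W$. Lemma 5, with $q=O(D)$, approximates each $\Pi_{B_s}g'$ uniformly within $s$. Let $h_s$ be the sum of this approximation and the approximation of $g''$.

Let $n_s$ be one plus the cost of the sets and records introduced in round $s$. Lemmas 7 and 5 give $\sum s^2n_s\le CDW^2$. The approximation of $\Pi_{B_s}g'$ has cost $O(\sum_{s'\ge s}n_{s'})$. Summing a geometric series gives $\sum s^2t_s\le CDW^2$.

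Finally put $g_s=r_s-r_{s/2}$, with $r_{s/2}=0$ for the smallest $s$. These functions have disjoint spectra, and $\sum_{s'\le s}g_{s'}=r_s$. The tail bound follows from
$$(|g_s|-2s)_+\le(|r_s|-s)_++(|r_{s/2}|-s/2)_+.\qquad∎$$

## 5. Proof of Theorem 1

We may assume $M\le N$. Let $\varepsilon=2^{-b}\le1/64$ be comparable to $c\delta/\log(2/\delta)$, where $c$ is sufficiently small. Set
$$\ell_0=\lceil C_0\log(M\varepsilon^{-1}\log N)\rceil,\qquad U=C_1\log\frac N{\varepsilon\eta},$$
with $C_1$ large in terms of $C_0$. Since $D(\ell_0)\le C\ell_0^2$, the hypothesis on $m$ gives
$$m\ge C_2\,\varepsilon^{-2}kU\big(D(\ell_0)+(\log\log N)^4\big),\tag{11}$$
with $C_2$ as large as we wish.

Call $\ell_0,2\ell_0,4\ell_0,\dots$ the *stages*, stopping at the first one that is at least $\log N$. At every stage $\ell$, both $M$ and $1/\varepsilon$ are at most $e^{\ell/10}$.

With probability at least $1-\eta$, the following holds for every stage $\ell$, every integer $t\ge1$, and every real function $Z$ and set $E$ of cost at most $t$ at that stage:
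$$\Big|\int Z\,d(\nu-Q)\Big|\le2\|Z\|_\infty\Big(\sqrt{Q(Z\ne0)\,\frac{tU}m}+\frac{tU}m\Big),\tag{12}$$
$$\nu(E)\le e^{\ell/8}Q(E)+\frac{8tU}{\ell m}.\tag{13}$$
Indeed, (12) fails with probability at most $2e^{-tU}$ by Bernstein's inequality. The bound $\mathbb Ee^{zm\nu(E)}\le\exp(me^zQ(E))$ with $z=\ell/8$ shows that (13) fails with probability at most $e^{-tU}$. By (1), there are at most $e^{tU/4}$ objects to consider at each stage, so a union bound applies.

Fix a sample satisfying (12) and (13). The rest of the proof is deterministic.

### 5.1 Small tails remain small on the sample

The factor $1/\ell$ in (13) cancels all but $\log^2\ell$ of the factor $D(\ell)$. This allows a downward induction through the stages.

**Lemma 9.** *For each stage $\ell$ there is $\rho_\ell\le C(\log\log N)^2\sqrt{U/m}$ such that, for all $g\in\mathcal S$ and $\sigma>0$,*
$$\|(|g|-\sigma)_+\|_2\le e^{-\ell}\quad\Longrightarrow\quad\|(|g|-4\sigma)_+\|_\nu\le\rho_\ell\|g\|_A+e^{-\ell/2}.$$

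*Proof.* At the last stage we can take $\rho_\ell=0$, because $\|\cdot\|_\infty\le\sqrt N\|\cdot\|_2$.

Let $\ell<\log N$ and assume the statement at stage $2\ell$. Apply Proposition 8 at stage $2\ell$, taking $W$ to be the least dyadic number that is at least $\max(\|g\|_A,\sqrt ke^{-2\ell})$. Put $R=\sum_s(|g_s|-8s)_+$. Then
$$|g-h_s|\le18s+R\qquad(s\in\Sigma).\tag{14}$$
We have $|\Sigma|\le e^{\ell/10}$ and $\sum_s\|g_s\|_A\le\|g\|_A$. The tail bounds for the $g_s$ and the induction hypothesis therefore give
$$\|R\|_2\le e^{-\ell},\qquad\|R\|_\nu\le\rho_{2\ell}\|g\|_A+e^{-9\ell/10}.$$

Let $v=(|g|-R)_+$, so that
$$(|g|-4\sigma)_+\le R+v1_{\{v>4\sigma\}}.$$
Consider a point where $v>4\sigma$ and $v>200e^{-2\ell}$. Since $v\le W$, there is $s\in\Sigma$ with $100s<v\le200s$, and this $s$ satisfies $\sigma<50s$. By (14), the point lies in $E_s=\{|h_s|>82s\}$, a set of cost $O(t_s)$.

For such $s$, (14) also gives $(|g|-\sigma)_++R>14s$ throughout $E_s$. Hence $s^2P(E_s)\le e^{-2\ell}$. By (13) at stage $2\ell$,
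$$\begin{aligned}\|v1_{\{v>4\sigma\}}\|_\nu^2&\le Ce^{-4\ell}+C\sum_{s>\sigma/50}s^2\nu(E_s)\\&\le Ce^{-4\ell}+C|\Sigma|Me^{-7\ell/4}+\frac{CD(2\ell)W^2U}{\ell m}\\&\le Ce^{-3\ell/2}+CW^2(\log\ell)^2\,\frac Um.\end{aligned}$$

Now use $W\le2\|g\|_A+2\sqrt ke^{-2\ell}$ and $kU\le m$. We obtain
$$\|(|g|-4\sigma)_+\|_\nu\le\Big(\rho_{2\ell}+C\log\ell\,\sqrt{U/m}\Big)\|g\|_A+Ce^{-3\ell/4}.$$
The last term is at most $e^{-\ell/2}$, so we may take $\rho_\ell=\rho_{2\ell}+C\log\ell\sqrt{U/m}$. There are $O(\log\log N)$ induction steps, and $\log\ell\le\log\log N$ in each. ∎

### 5.2 Comparing the two norms

Let $f$ be $k$-sparse with $\|f\|_2=1$. Apply Proposition 8 to $f$ at stage $\ell_0$, with $W\in[\sqrt k,2\sqrt k]$. Again put $R=\sum_s(|g_s|-8s)_+$. Proposition 8, Lemma 9 and (11) give
$$|f-h_s|\le18s+R,\qquad\|R\|_Q\le\varepsilon,\qquad\|R\|_\nu\le2\varepsilon.\tag{15}$$

Put $V=|f|+R$. For dyadic $y\in[\varepsilon,W]$, define
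$$A_y=\{V\ge y/2\},\qquad\varphi_y(z)=\min\{\max\{|z|,y\},2y\}^2-y^2.$$
The function $\varphi_y$ is $4y$-Lipschitz, takes values in $[0,3y^2]$, and vanishes for $|z|\le y$. Also $\big|\sum_y\varphi_y(f)-|f|^2\big|\le\varepsilon^2$.

Every dyadic $s\in[\varepsilon y,y/32]$ belongs to $\Sigma$. For $s=y/64$, put $Z_{y,s}=\varphi_y(h_s)$. For dyadic $s$ with $\varepsilon y\le s<y/64$, let $Z_{y,s}$ be $\varphi_y(h_s)-\varphi_y(h_{2s})$, truncated to the interval $[-216ys,216ys]$.

In both cases $|Z_{y,s}|\le216ys$, and $Z_{y,s}$ has cost $O(t_s+t_{2s})$. By (15), it vanishes outside $A_y$, and truncation changes it by at most $8yR1_{A_y}$. Without truncation, the sum over $s$ would telescope to $\varphi_y(h_{\varepsilon y})$. Therefore
$$\Big||f|^2-\sum_{y,s}Z_{y,s}\Big|\le\varepsilon^2+C\sum_y(\varepsilon y^2+byR)1_{A_y}\le\varepsilon^2+C\varepsilon V^2+CbRV.\tag{16}$$

By (12), the arithmetic–geometric mean inequality, and $y\le s/\varepsilon$,
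$$\Big|\int Z_{y,s}\,d(\nu-Q)\Big|\le C\varepsilon y^2Q(A_y)+\frac{Cs^2(t_s+t_{2s})U}{\varepsilon m}.$$
Each $y$ is paired with at most $b$ values of $s$, and each $s$ with at most $b$ values of $y$. Summing, and using Proposition 8 and (11),
$$\sum_{y,s}\Big|\int Z_{y,s}\,d(\nu-Q)\Big|\le Cb\Big(\varepsilon\|V\|_Q^2+\frac{D(\ell_0)kU}{\varepsilon m}\Big)\le Cb\varepsilon\big(1+\|f\|_Q^2\big).$$

Integrate (16) against $\nu$ and against $Q$, using (15) and Cauchy–Schwarz. Together with the last display, this gives
$$\big|\|f\|_\nu^2-\|f\|_Q^2\big|\le Cb\varepsilon\big(1+\|f\|_Q^2+\|f\|_\nu^2\big).$$
Our choice of $\varepsilon$ makes $Cb\varepsilon\le\delta/10$. Absorbing $\|f\|_\nu^2$ into the left side yields
$$\big|\|f\|_\nu^2-\|f\|_Q^2\big|\le\tfrac\delta2\big(1+\|f\|_Q^2\big).$$
This proves Theorem 1. ∎

**Remark.** Cyclicity was used only in Lemma 4, to describe a subgroup by one word. In a product of $d$ cyclic groups, every subgroup is generated by at most $d$ elements. Theorem 1 therefore also holds for $d$-dimensional discrete Fourier transforms, with a constant depending on $d$. In $\mathbb F_2^{\,n}$, a subgroup of size $k$ needs $\log_2k$ generators. These subgroups are the source of the Walsh lower bound in [BLLMR].
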